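\documentclass{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}

\title{A Polynomial Bound for\\ Lloyd's $k$-Means Method on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Lloyd's $k$-means method stops after $\Oh(n^8k^6)$ iterations on every set of $n$ weighted points on the real line, from every choice of $k$ initial centres.
Earlier bounds were exponential in $k$ or depended polynomially on the spread of the points.
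This settles the one-dimensional half of a conjecture of Arthur and Vassilvitskii (2006); in the plane, Vattani showed that exponentially many iterations may be needed.
The bound follows from a general theorem on monotone updates along a path.
The same theorem shows that alternating local search converges in polynomially many rounds for link paths with concave Monge weights, and hence for Chamberlin-Courant committees on single-peaked preference profiles.
\end{abstract}

\section{Introduction}

We study the worst-case number of iterations of Lloyd's method~\cite{Lloyd82}, the standard heuristic for $k$-means clustering.
The method maintains $k$ centres.
It assigns every point to its nearest centre, moves every centre to the mean of its points, and repeats until nothing changes.
Lloyd designed it for scalar quantisation, that is, for data on a line.

For $n$ points in $d$ dimensions, the number of iterations is at most $n^{\Oh(kd)}$~\cite{InabaKI94}.
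Arthur and Vassilvitskii~\cite{ArthurV06} gave the first superpolynomial lower bound, in high dimension, and conjectured that the worst case is superpolynomial exactly when $d\ge2$.
Vattani~\cite{Vattani11} proved one half of the conjecture with a planar instance that takes $2^{\Omega(n)}$ iterations.

The other half asks for a polynomial bound when $d=1$.
Dasgupta~\cite{Dasgupta03} gave a linear bound for $k<5$.
Har-Peled and Sadri~\cite{HarPeledS05} proved a lower bound of $\Omega(n)$ and an upper bound of $\Oh(n\Delta^2)$, where the {\it spread} $\Delta$ is the ratio of the largest to the smallest distance between points.
The spread is not bounded by any function of $n$, and it can be exponential in the length of the input.
To the best of our knowledge, the best bound in terms of $n$ and $k$ alone has remained essentially the number of ways to cut the points into at most $k$ intervals.
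This is $2^{\Theta(n)}$ when $k$ is proportional to $n$.
We give a polynomial bound.

\subsection{Our Contribution}

In Theorem~\ref{thm:lloyd} we show that Lloyd's method on the line stops after $\Oh(n^8k^6)$ iterations.
The coordinates, the weights and the initial centres are arbitrary.
Empty clusters are deleted, and ties are broken by either of the two usual deterministic rules (see Section~\ref{sec:prelim}).
We have not tried to optimise the exponents.

We view a clustering as a path along the line whose nodes are, alternately, cuts and centres.
One iteration re-optimises the odd nodes and then the even nodes.
The best position of a node can only move right when its two neighbours move right.
For a general link path, this is what the {\it concave Monge property} guarantees.
We call a process with this behaviour a {\it monotone run}, and in Theorem~\ref{thm:run} we bound the length of every monotone run.
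The proof never looks at the objective value, which explains why the spread plays no role.
As further consequences we obtain polynomial convergence of alternating local search for Monge link paths (Theorem~\ref{thm:monge}) and for the Chamberlin-Courant rule (Corollary~\ref{cor:cc}).

The proof has three steps.
\begin{enumerate}
\item We compare the paths at times $t$ and $t+s$.
For a fixed lag $s$, the number of their crossings cannot increase with $t$.
Hence a very long run contains a long {\it stable} window, in which none of these numbers changes.
\item In a stable window the paths form a braid, and one iteration acts on it by shifting the labels of the strands.
Suppose that a cut makes the same move in the same local situation at two times.
This gives a curve in the plane which can be made disjoint from its own shift.
\item By Hopf's theorem on chords, such a curve has nonzero winding.
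This winding is a difference of two integers of absolute value below $k$, one for each of the two times.
So the move is made fewer than $2k$ times, and the window is short.
\end{enumerate}

\subsection{Related Work}

We begin with work on Monge link paths.

\paragraph{The paper of Sornat, Vassilevska Williams and Xu~\cite{SornatVWX22}.}
Sornat et al.\ express a Chamberlin-Courant committee on a single-peaked profile as a path with a fixed number of links, and prove that the link weights have the concave Monge property.
They use this to find an optimal committee in almost linear time.
We use their formulation in Corollary~\ref{cor:cc}.
Clustering on the line is such an election: the points are the voters, and the squared distance is a single-peaked misrepresentation function.
Monge link paths are also the classical route to exact one-dimensional clustering~\cite{Schieber98,GronlundLMNSS17}, and Chi and Lian~\cite{ChiL26} recently found optimal ones in $\Oh(n\log n)$ time.
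These papers use the Monge structure to compute an optimum.
In Theorem~\ref{thm:monge} we use it to compare the states of a local search at different times.

\paragraph{Monotone dynamical systems.}
Counting the sign changes of a difference of two solutions goes back to Sturm.
Smillie~\cite{Smillie84} used such a count to prove convergence of cooperative tridiagonal differential equations, and Mallet-Paret and Smith~\cite{MalletParetS90} used one to reduce cyclic systems to the plane.
Ghrist, van den Berg and Vandervorst~\cite{GhristBV03} encode families of solutions as positive braids.
Our Lemma~\ref{lem:winding} is a variant of Brouwer's lemma on discs that are disjoint from their images (see~\cite{Franks88}), and its use of geodesics follows Handel~\cite{Handel99}.
We borrow all of these ideas.
They give qualitative statements; our task is to turn them into a bound on the number of steps of a finite system, in which coordinates are often tied.

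\paragraph{Other results on local search for $k$-means.}
Lloyd's method has polynomial smoothed complexity in every dimension~\cite{ArthurMR11}.
The Hartigan-Wong method, which moves one point at a time, can take $2^{\Omega(n)}$ steps already on the line~\cite{MantheyR24}.
Thus our result depends on the update rule and not only on the dimension.

\section{Preliminaries}\label{sec:prelim}

We define the processes that we study and state the topological facts that we use.

\paragraph{Lloyd's method.}
The input consists of reals $x_1<\dots<x_n$ with positive weights, and $k$ initial centres.
An {\it iteration} assigns every point to a nearest centre, deletes the centres that receive no point, and moves every other centre to the weighted mean of its points.
The method stops when an iteration reproduces the previous partition.
Ties are broken by one of the following rules, the same one throughout.
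Under the {\it priority rule}, a tied point goes to the nearest centre that comes first in a fixed ordering of the centres.
Under the {\it lazy rule}, it stays in its current cluster; the first iteration then uses the priority rule.

\paragraph{Link paths.}
Consider the graph on $\{0,\dots,N\}$ with an edge of weight $w(i,j)$ for all $i<j$.
An {\it $\ell$-link path} is a sequence $0=a_0<a_1<\dots<a_\ell=N$.
The weights have the {\it concave Monge property} if
$w(i,j)+w(i',j')\le w(i,j')+w(i',j)$ whenever $i\le i'<j\le j'$.

\paragraph{Monotone runs.}
In the next definition, the reader may think of $c_i$ as the $i$-th centre and of $b_i$ as the cut to its right.

\begin{definition}\label{def:run}
A \emph{monotone run} of length $T$ with parameters $(n,k)$ consists of tuples
$b(t)=(b_0(t),\dots,b_k(t))$ for $0\le t\le T$ and values $c_1(t),\dots,c_k(t)$ for $0\le t<T$.
Every coordinate takes values in its own linearly ordered set.
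Each $b_i$ takes at most $n$ values, $b_0$ and $b_k$ are constant, and $b(t+1)\ne b(t)$ for all $t<T$.
Moreover, for all $t,t'<T$:
\begin{itemize}
\item[\rm(M1)] for $1\le i\le k$, if $b_{i-1}(t)\le b_{i-1}(t')$ and $b_i(t)\le b_i(t')$, then $c_i(t)\le c_i(t')$;
\item[\rm(M2)] for $1\le i<k$, if $c_i(t)\le c_i(t')$ and $c_{i+1}(t)\le c_{i+1}(t')$, then $b_i(t+1)\le b_i(t'+1)$.
\end{itemize}
\end{definition}

In particular, $c_i(t)$ is determined by $b_{i-1}(t),b_i(t)$, and $b_i(t+1)$ is determined by $c_i(t),c_{i+1}(t)$.
Reversing the orders of all coordinates gives another monotone run.

\paragraph{Rows and sign words.}
A {\it row} is a finite sequence whose entries come from linearly ordered sets.
To compare rows $x$ and $x'$, mark position $q$ with $+$ if $x_q<x'_q$ and with $-$ if $x_q>x'_q$.
Leave the other positions unmarked.
Read from left to right, the marked positions split into maximal groups of equal sign, which we call {\it blocks} and number $1,2,\dots$.
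The {\it sign word} $W(x,x')$ lists the signs of the blocks.
We write $W\succeq W'$ if $W'$ is a subsequence of $W$.
Deleting positions replaces the sign word by a subsequence.
If the word stays the same, then every block has kept at least one position.

\paragraph{Walks and braids.}
For $u\in\Z$ let $p_u=2^u/(1+2^u)$, viewed as a point of the plane $\CC$.
Let $I$ be a finite set of consecutive integers, which we call {\it strands}.
A {\it walk} is a sequence of linear orders of $I$ that begins with the natural order.

A walk describes a motion of points.
Strand $u$ starts at $p_u$.
For a step from an order $\sigma$ to an order $\tau$, we sort $\sigma$ into $\tau$ by swapping neighbours, each pair at most once.
A swap is an anticlockwise half-turn of the two points about their midpoint.
We may also slide the points along the real axis without changing their order.
We denote the braid of this step by $[\sigma\to\tau]$.
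It is well defined by the following fact.

\begin{fact}[{\cite[Section 2]{ElrifaiM94}}]\label{fact:simple}
A positive braid in which any two strands cross at most once is determined by its permutation.
\end{fact}

Thus any sequence of steps from $\sigma$ to $\tau$ in which every pair is swapped at most once has braid $[\sigma\to\tau]$.
Also, erasing a strand from the braid of a walk gives the braid of the walk restricted to the other strands.

\paragraph{Discs.}
The motion of a walk extends to an isotopy of the plane that starts at the identity; let $H$ be its last homeomorphism.
Let $Q$ be an interval of the last order of the walk.
A {\it round disc} of $Q$ is a closed Euclidean disc, centred on the real axis, that has the final points of $Q$ in its interior and contains no other final point.
Its preimage under $H$ is the {\it disc of $Q$} for this walk.
Up to isotopies that fix the points $p_u$, $u\in I$, it depends only on $Q$ and on the braid~\cite[Chapter 9]{FarbM12}.
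We write $D\sqsubseteq D'$ if such an isotopy moves $D$ into $D'$.
This relation is transitive.

\paragraph{Curves.}
An {\it $I$-curve} is a continuous path in the sphere $\CC\cup\{\infty\}$ that joins two different points $p_u,p_v$ with $u,v\in I$, and otherwise avoids all points $p_r$ with $r\in I$.
An {\it $I$-homotopy} is a homotopy through $I$-curves with the same ends.
If an $I$-curve lies in $D$ and $D\sqsubseteq D'$, then it is $I$-homotopic to a curve in $D'$.

\begin{fact}[Hopf's chord theorem~\cite{Hopf37}]\label{fact:hopf}
If a compact connected set $E\subset\CC$ is disjoint from $E+1$, then it is disjoint from $E+q$ for every positive integer $q$.
\end{fact}

We also use basic hyperbolic geometry; see~\cite[Chapter 1]{FarbM12}.
A once-punctured torus has a complete hyperbolic metric in which the puncture is a cusp.
A path between two different cusps of a complete hyperbolic surface lifts to paths in the hyperbolic plane, each with two distinct ideal endpoints.
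Homotopies of the path do not move these endpoints.

\section{Sign Words and Discs}\label{sec:tools}

In this section we prove four lemmas that prepare the bound on monotone runs.
For a monotone run and a time $t<T$, consider the following five rows:
\begin{align*}
 b(t)&=(b_0,\ b_1(t),\ \dots,\ b_{k-1}(t),\ b_k),\\
 e(t)&=(b_0,\ c_1(t),\ b_1(t),\ c_2(t),\ \dots,\ c_k(t),\ b_k),\\
 c(t)&=(b_0,\ c_1(t),\ \dots,\ c_k(t)),\\
 f(t)&=(b_0,\ c_1(t),\ b_1(t+1),\ c_2(t),\ \dots,\ c_k(t),\ b_k),\\
 b^+(t)&=b(t+1).
\end{align*}
Each row arises from the preceding one by inserting or deleting positions.
All of them start with the constant entry $b_0$.

\begin{lemma}\label{lem:signs}
For all $t,t'<T$,
\[
 W(b(t),b(t'))=W(e(t),e(t'))\ \succeq\ W(c(t),c(t'))=W(f(t),f(t'))\ \succeq\ W(b^+(t),b^+(t')).
\]
\end{lemma}
\begin{proof}
By (M1), if the position of $c_i$ is marked, then the position of $b_{i-1}$ or that of $b_i$ has the same mark.
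So every mark inserted on the way from $b$ to $e$ stands next to an equal old mark, and the sign word does not change.
The same argument with (M2) applies on the way from $c$ to $f$.
The other two relations hold because positions are deleted.
\end{proof}

Next we attach walks to rows.
Let $x=(x(u))_{u\in I}$ be a family of rows with positions $0,1,2,\dots$, whose entry at position $0$ is constant.
We call the family {\it increasing} if $W(x(u),x(v))$ starts with $+$ for all $u<v$.
For each position $q$, let $\lambda^x_q$ be the order of $I$ that sorts the strands lexicographically by
\[
 \bigl(x_q(u),\ x_{q-1}(u),\ \dots,\ x_0(u),\ u\bigr).
\]
Then $\lambda^x_0,\dots,\lambda^x_q$ is a walk.
We denote its braid by $\beta^x_q$, and the disc of an interval $Q$ of $\lambda^x_q$ by $D^x_q(Q)$.
If we prescribe the entries at some consecutive positions ending at $q$, then the strands with these entries form an interval of $\lambda^x_q$.

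Let $x$ be increasing and let $u<v$.
The {\it height} $h^x_q(u,v)$ is the number of the block that contains the last marked position up to and including $q$.
If there is no such position, the height is $1$.
The height is non-decreasing in $q$, it grows by at most one per position, and
\begin{equation}\label{eq:height}
 u\text{ precedes }v\text{ in }\lambda^x_q\quad\Longleftrightarrow\quad h^x_q(u,v)\text{ is odd}.
\end{equation}
Hence $u$ and $v$ are swapped exactly $h^x_q(u,v)-1$ times in the walk $\lambda^x_0,\dots,\lambda^x_q$.

The following lemma says that deleting positions changes the braid by a single step, provided that no sign word changes.
The positions that remain keep their names.

\begin{lemma}\label{lem:subrow}
Let $x$ be an increasing family, and let $y$ be obtained from it by deleting some positions other than $0$.
Suppose that $W(y(u),y(v))=W(x(u),x(v))$ for all $u,v\in I$.
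Then, for every remaining position $q$, the braid $\beta^x_q$ equals $\beta^y_q$ followed by $[\lambda^y_q\to\lambda^x_q]$.
\end{lemma}
\begin{proof}
We use induction on $q$.
For $q=0$ all three braids are trivial.
Let $q>0$ and let $o$ be the last remaining position before $q$.
It suffices to show that the two sequences
\[
 \lambda^y_o,\ \lambda^x_o,\ \lambda^x_{o+1},\ \dots,\ \lambda^x_q
 \qquad\text{and}\qquad
 \lambda^y_o,\ \lambda^y_q,\ \lambda^x_q
\]
have the same braid.

Fix $u<v$.
Every block of this pair keeps a position, so the blocks have the same numbers in $x$ and in $y$.
Therefore
\[
 h^y_o\le h^x_o\le h^x_{o+1}\le\dots\le h^x_q
 \qquad\text{and}\qquad
 h^y_o\le h^y_q\le h^x_q .
\]
If $h^x_q=h\ge2$, then block $h-1$ lies before $q$ and contains a remaining position.
This position is at most $o$, so $h^y_o\ge h-1$.
Thus $h^x_q\le h^y_o+1$ in all cases.
By~\eqref{eq:height}, the pair is swapped at most once in each sequence, and Fact~\ref{fact:simple} applies.
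\end{proof}

Discs can be compared across a single step, in either direction.

\begin{lemma}\label{lem:nested}
Let two walks end in orders $\sigma$ and $\tau$, and let the braid of the second be that of the first followed by $[\sigma\to\tau]$.
Let $Q\subseteq Q'$, where one of the two sets is an interval of $\sigma$ and the other is an interval of $\tau$.
Let $D$ and $D'$ be the discs of $Q$ and $Q'$ for the corresponding walks.
Then $D\sqsubseteq D'$.
\end{lemma}
\begin{proof}
Suppose first that $Q=Q'$.
We can perform the step by treating a round disc of $Q$ as one thick point, and afterwards sorting $Q$ inside this disc.
Every pair is swapped at most once, so this motion has braid $[\sigma\to\tau]$.
It carries a round disc of $Q$ to a round disc of $Q$.
Hence $D$ and $D'$ are isotopic.

In general, take the order in which $Q'$ is an interval, and rearrange the elements of $Q'$ according to the other order.
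Call the result $\nu$.
Both $Q$ and $Q'$ are intervals of $\nu$.
Every pair is ordered in $\nu$ as in $\sigma$ or as in $\tau$, so $[\sigma\to\tau]$ equals $[\sigma\to\nu]$ followed by $[\nu\to\tau]$.
By the first case, $D$ and $D'$ are isotopic to the discs of $Q$ and $Q'$ for the first walk extended by $\nu$.
In $\nu$ the two round discs can be chosen nested.
\end{proof}

The last lemma of this section is purely topological.
The M\"obius map $g(z)=2z/(1+z)$ fixes $0$ and $1$, and satisfies $g(p_u)=p_{u+1}$ for every $u\in\Z$.
It will represent the passage of one unit of time.

\begin{lemma}\label{lem:winding}
Let $J=\{0,\dots,S-1\}$ and $J'=\{1,\dots,S\}$.
Let $\calA$ and $\calB$ be disjoint closed topological discs whose boundaries avoid all points $p_r$ and the segments $[0,p_1]$ and $[p_{S-1},1]$.
Let $\alpha$ be a $J$-curve from $p_u$ to $p_v$, where $0<u<v<S-1$.
Suppose that $\alpha$ is $J$-homotopic to a curve in $\calA$, and that $g(\alpha)$ is $J'$-homotopic to a curve in $\calB$.
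Then the total change of
\[
 \arg\frac{z-p_0}{z-p_{S-1}}
\]
along $\alpha$ is not zero.
\end{lemma}
\begin{proof}
Assume that the total change is zero.

{\bf Adding punctures.}
Let $Y$ be the sphere without $p_0,\dots,p_{S-1}$, and let $X$ be $Y$ without the segments $[0,p_0]$ and $[p_{S-1},1]$.
Each of these segments contains only one puncture of $Y$, at one of its ends.
So we can push $\alpha$ off the segments over their other ends, and assume that it avoids them.
This is a $J$-homotopy, and it preserves all hypotheses and the total change of the argument.

Take small disc neighbourhoods of the two segments that avoid $\alpha$, the boundary of $\calA$ and the other punctures of $Y$.
There is a homeomorphism from $Y$ to $X$ which maps each neighbourhood into itself and is the identity elsewhere.
It fixes $\alpha$ and maps $\calA\cap Y$ into $\calA$.
Applying it to the given homotopy, we obtain a homotopy within $X$ from $\alpha$ to a curve $\alpha_1$ in $\calA$.
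Here and below, the fixed ends of the curves are allowed to be punctures.

The segments removed from $g(Y)$ to form $g(X)$ are $[0,p_1]$ and $[p_S,1]$.
They avoid $g(\alpha)$ and the boundary of $\calB$.
So, in the same way, $g(\alpha)$ is homotopic within $g(X)$ to a curve $\alpha_2$ in $\calB$.
Both $X$ and $g(X)$ are contained in
\[
 Z=(\CC\cup\{\infty\})\setminus\bigl(\{0,1\}\cup\{p_r:r\in\Z\}\bigr).
\]

{\bf Lifting.}
The coordinate $\zeta=\log_2\frac{z}{1-z}$ identifies the universal cover of the sphere without $0$ and $1$ with $\CC$.
The preimage of $Z$ is $\CC\setminus\Lambda$, where $\Lambda=\Z+\frac{2\pi i}{\ln2}\Z$.
The integer $r$ lies over $p_r$, and $g$ lifts to $\zeta\mapsto\zeta+1$.

Outside the two segments removed from $Y$, the functions $(z-p_0)/z$ and $(z-p_{S-1})/(z-1)$ have single-valued arguments, which vanish at $p_u$ and $p_v$.
Hence the total change of $\arg\frac{z}{1-z}$ along $\alpha$ is also zero.
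So the lift $\tilde\alpha$ of $\alpha$ that starts at $u$ ends at $v$.
Lifting the two homotopies, we find that, in $\CC\setminus\Lambda$, the curves $\tilde\alpha$ and $\tilde\alpha+1$ are homotopic to lifts $\tilde\alpha_1$ and $\tilde\alpha_2$ of $\alpha_1$ and $\alpha_2$.
These two lifts are disjoint, ends included, because $\calA$ and $\calB$ are disjoint.
In particular, $u,v,u+1,v+1$ are four different points.

{\bf Straightening.}
The surface $\CC\setminus\Lambda$ covers a once-punctured torus.
So it has a complete hyperbolic metric in which the lattice points are cusps and $\zeta\mapsto\zeta+1$ is an isometry.
Let $\gamma$ be the geodesic homotopic to $\tilde\alpha$.
Then $\gamma+1$ is the geodesic homotopic to $\tilde\alpha+1$.

Suppose that $\gamma$ meets $\gamma+1$.
Then some lifts of these geodesics to the hyperbolic plane meet.
Their four ideal endpoints are distinct, and therefore alternate on the boundary circle.
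The lifts of $\tilde\alpha_1$ and $\tilde\alpha_2$ with the same ideal endpoints must then meet, which is impossible.

Thus the compact connected set $E=\gamma\cup\{u,v\}$ is disjoint from $E+1$.
But $v$ belongs to both $E$ and $E+(v-u)$.
This contradicts Fact~\ref{fact:hopf}.
\end{proof}

\section{Stable Windows and the Length of Monotone Runs}\label{sec:runs}

In this section we fix a monotone run with parameters $(n,k)$.
We assume $k\ge2$, since otherwise its length is zero.
A sign word of two rows $b(t),b(t')$ has at most $k-1$ letters.

A {\it window} of length $S$ is a set of times $\{t_0,\dots,t_0+S\}\subseteq\{0,\dots,T\}$.
It is {\it stable} if
\[
 W(b(t),b(t'))=W(b(t+1),b(t'+1))\qquad\text{for all }t_0\le t<t'<t_0+S.
\]
A window contained in a stable window is stable.
When we consider one stable window, we renumber its times as $0,\dots,S$.
The words $W(b(t),b(t+1))$ for $0\le t<S$ are equal and nonempty.
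After reversing all orders if necessary, we may assume that they start with $+$.
Then $b(0),\dots,b(S)$ increase lexicographically, so they form an increasing family.

The following lemma is the core of the proof.
It limits the moves of a coordinate between two steps in which this coordinate and all earlier ones are at rest.

\begin{lemma}\label{lem:returns}
Let $\{0,\dots,S\}$ be a stable window and let $1\le j<k$.
Suppose that $b_i(0)=b_i(1)$ and $b_i(S-1)=b_i(S)$ for all $i\le j$.
Then there are at most $2kn^3$ times $u<S$ with $b_j(u+1)\ne b_j(u)$.
\end{lemma}
\begin{proof}
Let $J=\{0,\dots,S-1\}$.
Fix a time in $J$ at which $b_j$ moves, say from the value $\xi$ to the value $\xi'\neq\xi$.
Let $U$ be the set of times in $J$ at which $(b_{j-1},b_j,b_{j+1})$ is the same as at the fixed time.
There are at most $n^3$ such triples, so it suffices to show that $|U|\le2k$.
By (M1) and (M2), the coordinate $b_j$ moves from $\xi$ to $\xi'$ at every time in $U$.
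In particular, $0$ and $S-1$ are not in $U$.

For $r\in\{0,S-1\}$ and $u\in U$, let $\kappa(r,u)$ be the number of swaps of $r$ and $u$ in the walk $\lambda^b_0,\dots,\lambda^b_{j+1}$.
It lies between $0$ and $k-2$.
We will show that
\[
 \Phi(u)=\kappa(0,u)-\kappa(S-1,u)
\]
is injective on $U$, which gives $|U|\le2k-3$.

{\bf Following one iteration.}
Consider the five families $b,e,c,f,b^+$ on the strands $J$.
By stability and Lemma~\ref{lem:signs}, every pair of strands has the same sign word in all five families.
In particular, they are all increasing.

Each line of the following table defines a disc $D^x_q(Q)$.
The set $Q$ consists of the strands that agree with the fixed time on the listed entries, and $q$ is the position of the last listed entry.
The listed entries are consecutive in the row, so $Q$ is an interval of $\lambda^x_q$.
\begin{center}
\begin{tabular}{ccl}
\toprule
disc & family $x$ & prescribed entries\\
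\midrule
$D_0$ & $b$ & $b_j$\\
$D_1$ & $b$ & $b_{j-1},\ b_j,\ b_{j+1}$\\
$D_2$ & $e$ & $b_{j-1},\ c_j,\ b_j,\ c_{j+1},\ b_{j+1}$\\
$D_3$ & $e$ & $c_j,\ b_j,\ c_{j+1}$\\
$D_4$ & $c$ & $c_j,\ c_{j+1}$\\
$D_5$ & $f$ & $c_j,\ b^+_j,\ c_{j+1}$\\
$D_6$ & $f$ & $b^+_j$\\
$D_7$ & $b^+$ & $b^+_j$\\
\bottomrule
\end{tabular}
\end{center}
Let $Q_i$ be the set that defines $D_i$.
Then $Q_1=U$, and
\[
 Q_0\supseteq Q_1=Q_2\subseteq Q_3\subseteq Q_4=Q_5\subseteq Q_6=Q_7,
\]
where $Q_1=Q_2$ follows from (M1) and $Q_4=Q_5$ from (M2).

The braids of consecutive lines differ by one step.
For the pairs $(D_0,D_1)$, $(D_2,D_3)$ and $(D_5,D_6)$ this holds by definition, since they use adjacent positions of one family.
For the other four pairs it is Lemma~\ref{lem:subrow}.
Lemma~\ref{lem:nested} therefore gives
\begin{equation}\label{eq:discs}
 D_1\sqsubseteq D_0\qquad\text{and}\qquad D_1\sqsubseteq D_2\sqsubseteq\dots\sqsubseteq D_7 .
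\end{equation}

{\bf Two disjoint discs.}
Now consider the walk $\lambda^b_0,\dots,\lambda^b_j$ on all strands $\{0,\dots,S\}$.
The sets $\{t:b_j(t)=\xi\}$ and $\{t:b_j(t)=\xi'\}$ are disjoint intervals of its last order.
Let $\calA$ and $\calB$ be their discs, obtained from disjoint round discs by the same homeomorphism.

The strands $0$ and $1$ agree on $b_0,\dots,b_j$.
So they are neighbours in every order of the walk and are never swapped.
The same holds for $S-1$ and $S$.
We can therefore perform the motion with each of these two pairs inside a disc that travels as one thick point.
We choose these discs so that they initially contain $[0,p_1]$ and $[p_{S-1},1]$, respectively, and shrink them before the first swap.
At the end, each of them can be taken to lie in the interior or in the exterior of each of the two round discs.
Then the boundaries of $\calA$ and $\calB$ avoid both segments, as required in Lemma~\ref{lem:winding}.

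If we erase the strand $S$, then $\calA$ becomes $D_0$, up to isotopy.
If we erase the strand $0$ instead, then the walk becomes that of the family $b^+$, with every strand $u$ renamed $u+1$.
Hence $\calB$ becomes the image of $D_7$ under the homeomorphism that slides $p_0,\dots,p_{S-1}$ along the real axis to $p_1,\dots,p_S$.
On the sphere, this homeomorphism is isotopic to $g$ through maps that send $p_u$ to $p_{u+1}$ for all $u\in J$.
Indeed, the two maps agree on these points, and both preserve the oriented real circle and each of the two half-planes.
So $\calB$ is isotopic to $g(D_7)$ on the sphere, with $p_1,\dots,p_S$ fixed.

{\bf Winding.}
Let $u<v$ belong to $U$, and let $\alpha$ be a $J$-curve from $p_u$ to $p_v$ inside $D_1$.
By~\eqref{eq:discs} and the previous paragraph, $\alpha$ satisfies the hypotheses of Lemma~\ref{lem:winding}.
For $r\in\{0,S-1\}$, let $\theta_r$ be the total change of $\arg(z-p_r)$ along $\alpha$.
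The lemma gives $\theta_0\ne\theta_{S-1}$.

It remains to compute $\theta_r$.
Let $(H_s)_{s\in[0,1]}$ be the isotopy that defines $D_1$, and parametrise $\alpha$ by $y\in[0,1]$.
The function
\[
 (s,y)\longmapsto H_s(\alpha(y))-H_s(p_r)
\]
has no zero on the unit square, so its argument has total change zero around the boundary.
On the side $s=0$ the change is $\theta_r$.
On the side $s=1$ it is zero, because the curve lies in a round disc that does not contain $H_1(p_r)$, and its ends lie on the real axis on the same side of $H_1(p_r)$.
On the sides $y=0$ and $y=1$ the changes are $\pi\kappa(r,u)$ and $\pi\kappa(r,v)$.
Indeed, a swap of the pair in question contributes $\pi$, while every other swap keeps their horizontal order and contributes nothing.
Hence $\theta_r=\pi(\kappa(r,u)-\kappa(r,v))$, and
\[
 \pi\bigl(\Phi(u)-\Phi(v)\bigr)=\theta_0-\theta_{S-1}\ne0.\qedhere
\]
\end{proof}

To find suitable steps at rest, we look at the first coordinate that moves in each step.

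\begin{lemma}\label{lem:window}
Every stable window has length at most $3k^2n^4$.
\end{lemma}
\begin{proof}
Let the window be $\{0,\dots,S\}$.
For $u<S$, let $\varphi(u)$ be the least $j$ with $b_j(u+1)\ne b_j(u)$.
We call $u$ {\it covered} if there are times $u'<u<u''<S$ with $\varphi(u')>\varphi(u)$ and $\varphi(u'')>\varphi(u)$.

Suppose that some covered time $u$ has $\varphi(u)=j$.
Let $u'$ and $u''$ be the first and the last time at which $\varphi$ exceeds $j$.
All covered times with $\varphi=j$ lie between them, and Lemma~\ref{lem:returns} applies to the window $\{u',\dots,u''+1\}$.
Summing over $j$, the number $M$ of covered times is at most $2k^2n^3$.

Among the uncovered times, no value of $\varphi$ is smaller than both an earlier and a later one.
So on these times $\varphi$ first weakly increases and then weakly decreases, and it changes fewer than $2k$ times.
Hence the uncovered times split into at most $M+2k$ intervals of consecutive times on which $\varphi$ is constant.
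On an interval with $\varphi=j$, the coordinate $b_j$ increases in every step, so the interval has at most $n-1$ elements.
Altogether,
\[
 S\le M+(n-1)(M+2k)\le2k^2n^4+2kn\le3k^2n^4.\qedhere
\]
\end{proof}

Lemma~\ref{lem:signs} limits the number of windows that are not stable, and we obtain the following theorem.

\begin{theorem}\label{thm:run}
Every monotone run with parameters $(n,k)$ has length less than $16n^8k^5$.
\end{theorem}
\begin{proof}
Let $L=3k^2n^4+1$.
Call a pair $(t,s)$ with $1\le s<L$ and $t+s<T$ a {\it drop} if
\[
 W(b(t+1),b(t+s+1))\ne W(b(t),b(t+s)).
\]
Fix $s$.
By Lemma~\ref{lem:signs}, the length of $W(b(t),b(t+s))$ never increases with $t$, and it decreases at every drop.
So there are at most $(k-1)(L-1)$ drops in total.

By Lemma~\ref{lem:window}, none of the windows $\{iL,\dots,(i+1)L\}$ with $0\le i<\lfloor T/L\rfloor$ is stable.
Each of them therefore gives a drop with $iL\le t<(i+1)L$, and these drops are distinct.
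Thus $\lfloor T/L\rfloor\le(k-1)(L-1)$, and $T<kL^2\le16n^8k^5$.
\end{proof}

\section{Lloyd's Method and Concave Monge Link Paths}\label{sec:applications}

It remains to check that the processes from the introduction are monotone runs.

\begin{theorem}\label{thm:lloyd}
On $n$ weighted points on the real line and any $k$ initial centres, Lloyd's method stops after $\Oh(n^8k^6)$ iterations, under the priority rule and under the lazy rule.
\end{theorem}
\begin{proof}
After the first iteration the clusters are intervals of points, and their means increase strictly from left to right.
At most $k-1$ iterations delete a centre.
They split the execution into at most $k$ phases.
Consider a phase with $k'\le k$ clusters, omitting the final iteration that changes nothing.
By Theorem~\ref{thm:run}, it suffices to show that the phase is a monotone run with parameters $(n,k')$.

Let $b_i(t)$ be the number of points in the first $i$ clusters at time $t$, and let $\mu_i(t)$ be the mean of the $i$-th cluster.
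We set $c_i(t)=(\mu_i(t),b_i(t))$ and order these pairs lexicographically.

{\bf Condition (M1).}
The mean of an interval of points increases strictly when we add points on its right.
It also increases strictly when we remove some, but not all, of its points from the left.
So if $b_{i-1}(t)\le b_{i-1}(t')$ and $b_i(t)\le b_i(t')$, then either the $i$-th cluster is the same at both times, or $\mu_i(t)<\mu_i(t')$.
In both cases $c_i(t)\le c_i(t')$.

{\bf Condition (M2).}
Let $z(t)=(\mu_i(t)+\mu_{i+1}(t))/2$.
Then $b_i(t+1)$ counts the points smaller than $z(t)$, together with the point equal to $z(t)$ if it exists and is sent to the left.
Suppose that $c_i(t)\le c_i(t')$ and $c_{i+1}(t)\le c_{i+1}(t')$, so that $z(t)\le z(t')$.
If $z(t)<z(t')$, then clearly $b_i(t+1)\le b_i(t'+1)$.

If $z(t)=z(t')$, then $\mu_i(t)=\mu_i(t')$, and hence $b_i(t)\le b_i(t')$.
Only a point $x_r=z(t)$ needs attention.
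The priority rule treats it in the same way at both times, because the centres keep their left-to-right order.
Since $x_r$ lies between the two means, it belongs to cluster $i$ or $i+1$.
So the lazy rule sends it to the left exactly when $r\le b_i$.
If this happens at time $t$, then it also happens at time $t'$.
\end{proof}

We now turn to arbitrary link paths.
A {\it round of alternating local search} on a path $a_0<\dots<a_\ell$ first updates all inner nodes with odd index and then all inner nodes with even index.
An update replaces $a_i$ by the least $a$ with $a_{i-1}<a<a_{i+1}$ that minimises $w(a_{i-1},a)+w(a,a_{i+1})$.

\begin{theorem}\label{thm:monge}
If the weights on $\{0,\dots,N\}$ have the concave Monge property, then alternating local search from any $\ell$-link path reaches a fixed path after $\Oh(N^8\ell^5)$ rounds.
\end{theorem}
\begin{proof}
We first show that an update is monotone in the two neighbours, by the standard exchange argument~\cite{Topkis78}.
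Let $l\le l'$ and $r\le r'$.
Let $a$ be the least minimiser of $F(y)=w(l,y)+w(y,r)$, and let $a'$ be the least minimiser of $F'(y)=w(l',y)+w(y,r')$.
Suppose that $a'<a$.
Then $l\le l'<a'<a<r\le r'$, so both nodes are allowed in both problems.
Two applications of the Monge inequality give $F(a')+F'(a)\le F(a)+F'(a')$.
Since $F'(a)\ge F'(a')$, we get $F(a')\le F(a)$, contrary to the choice of $a$.

If $\ell$ is odd, append a constant node $a_{\ell+1}=N$.
Let $b_i(t)$ be $a_{2i}$ after $t$ rounds, and let $c_i(t)$ be $a_{2i-1}$ after $t+1$ rounds.
As long as $b$ changes, this is a monotone run with parameters $(N,\lceil\ell/2\rceil)$.
Once $b(t+1)=b(t)$, no round after round $t+1$ changes the path.
The bound follows from Theorem~\ref{thm:run}.
\end{proof}

For a single-peaked profile with $m$ candidates, Sornat et al.~\cite[Section 3]{SornatVWX22} construct concave Monge weights on $\{0,\dots,m+1\}$ with the following property.
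The inner nodes of a $(k+1)$-link path form a committee of size $k$, and the weight of the path is the total Chamberlin-Courant misrepresentation of this committee plus a constant.
Theorem~\ref{thm:monge} thus has the following consequence.

\begin{corollary}\label{cor:cc}
Number the members of a size-$k$ committee along the axis of a single-peaked profile with $m$ candidates.
Alternately replace the odd-numbered and the even-numbered members, each by the leftmost candidate between its neighbours that minimises the total misrepresentation.
Then the committee stops changing after $\Oh(m^8k^5)$ rounds, regardless of the number of voters and of the misrepresentation values.
\end{corollary}

\section{Conclusions}

We proved that Lloyd's method needs only polynomially many iterations on the line (Theorem~\ref{thm:lloyd}).
Together with Vattani's construction~\cite{Vattani11}, this shows that its worst case is polynomial exactly in dimension one.

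Our exponents are probably far from the truth.
The proof of Theorem~\ref{thm:run} squares the length of a stable window, and Lemma~\ref{lem:returns} treats each of $n^3$ local situations separately.
Is the number of iterations always $\Oh(nk)$?

The comparison of different times requires that the same local situation always leads to the same update.
For this reason the proof does not cover an adversary who resolves the same tie differently at different times.
Nor does it cover variants that keep or relocate the centre of an empty cluster.
We leave the worst case of these variants open.

\end{document}
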